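\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[english]{babel}
\usepackage{enumerate}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{conjecture}[proposition]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eu}[1]{\mathfrak{#1}}
\newcommand{\id}[1]{\mathcal{#1}}
\newcommand{\rf}[1]{(\ref{#1})}
\newcommand{\Norm}{\mathbf{N}}
\newcommand{\rad}{\operatorname{rad}}

\begin{document}

\title{On the exponent in the equation $\frac{X^n-1}{X-1} = Y^q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\frac{X^p-1}{X-1} = p^e Y^q$, $e \in \{0,1\}$, in which the prime $p$ and the exponent $q$ are both unknown. We prove that every non-trivial solution satisfies $q \leq C \sqrt{p}\,(\log p)^3$, with an effective absolute constant $C$. Earlier bounds were quadratic in $p$. The bound drops to $C (\log p)^6$, unless the relative class group of the $p$-th cyclotomic field has almost $q^{(p-1)/2}$ elements of order dividing $q$. It follows that the Nagell--Ljunggren equation $\frac{X^n-1}{X-1} = Y^q$ has only finitely many solutions with $q \geq n^{1/2+\varepsilon}$. The same holds for $X^n - 1 = B Z^q$, with $B$ among the unknowns, when $n$ is coprime to $\varphi(\rad(B))$. The proof is a form of Runge's method which uses exponentially many binomial series at once.
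\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime and $d = (p-1)/2$. We denote by $\id{C}_p$ the class group of the $p$-th cyclotomic field, taken modulo the classes which come from the maximal real subfield. Its order is the relative class number $h_p^-$. For an integer $q \geq 2$ we put
\[ h_p[q] = | \{ c \in \id{C}_p \ : \ c^q = 1 \} |. \]
Thus $h_p[q]$ divides $h_p^-$. If $q$ is prime, it equals $q^r$, where $r$ is the $q$-rank of $\id{C}_p$. For a non-zero integer $B$ we write $\varphi^*(B) = \varphi(\rad(|B|))$.

This paper is concerned with the Nagell--Ljunggren equation
\begin{equation}
\label{nl}
\frac{X^n-1}{X-1} = Y^q, \qquad |X|, |Y|, q \geq 2, \quad n \geq 3,
\end{equation}
and with the binary equation
\begin{equation}
\label{bin}
X^n - 1 = B Z^q, \qquad (n, \varphi^*(B)) = 1, \quad |Z| \geq 2, \quad n, q \geq 3.
\end{equation}
Both lead to the cyclotomic norm equation
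\begin{equation}
\label{norm}
\frac{X^p-1}{X-1} = p^e Y^q, \qquad |X|, Y, q \geq 2, \quad e \in \{0,1\}.
\end{equation}
All unknowns are integers, and $q$ need not be a prime. The central problem in this subject is the following.

\begin{conjecture}
\label{conj}
Equation \rf{nl} has only finitely many solutions $(X,Y;n,q)$.
\end{conjecture}

The known solutions have $(X,n) = (3,5)$, $(7,4)$, $(18,3)$ or $(-19,3)$. Nagell \cite{Na} and Ljunggren \cite{Lj} treated the cases $q = 2$, $3 \mid n$ and $4 \mid n$, and Bennett \cite{Be} the case $n \equiv 1 \bmod q$. Bugeaud and Mih\u{a}ilescu \cite{BuM}, and then Bennett and Levin \cite{BL}, bounded the number of prime factors of $n$. Upper bounds for $q$ in terms of $p$ were given by Bugeaud, Hanrot and Mignotte \cite{BHM} and by Mih\u{a}ilescu \cite{Mi2}. The best of these are of order $p^2$.

The diagonal case $q = p$ of \rf{norm} was studied in \cite{Mi3} under conditions on the class group. Bartolom\'e and Mih\u{a}ilescu \cite{BM1} reduced the case $q = n$ of \rf{bin} to it. They conjectured that $18^3 - 1 = 17 \cdot 7^3$ is then the only solution; for negative $X$ one has to add $(-19)^3 - 1 = 20 \cdot (-7)^3$. As Bennett and Levin point out, the methods of these papers do not give finiteness for \rf{nl} even on the line $q = n$.

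We shall obtain finiteness in the whole region $q \geq n^{1/2+\varepsilon}$, without any hypothesis on class numbers. Our main result is:

\begin{theorem}
\label{main}
There is an effectively computable absolute constant $C$ such that the following holds for the solutions of \rf{norm}.
\begin{enumerate}[A]
\item \label{A} Every solution satisfies $q \leq C \sqrt{p}\, (\log p)^3$.
\item \label{B} If $h_p[q]^{1/d} \leq q / \left(C (\log q)^3\right)$, then
\[ q \leq C (\log p)^6 \qquad \hbox{and} \qquad \log |X| \leq C (\log p)^3. \]
\end{enumerate}
\end{theorem}

Point \ref{B} shows in particular that $q \ll (\log p)^6$ when $q$ is coprime to $h_p^-$. For prime $q$ it suffices that the $q$-rank of $\id{C}_p$ be at most $(1-\varepsilon) d$; see Corollary \ref{rank}. For arbitrary $n$ we deduce:

\begin{theorem}
\label{general}
There is an effectively computable absolute constant $C$ such that every solution of \rf{nl} or of \rf{bin} satisfies
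\[ q \leq C \sqrt{n}\, (\log n)^3. \]
Here $n$ may be replaced by any of its odd prime divisors. For each $\varepsilon > 0$, the two equations have only finitely many solutions $(X,Y;n,q)$, respectively $(X,Z;B,n,q)$, with $q \geq n^{1/2+\varepsilon}$. These solutions are effectively bounded.
\end{theorem}

The case $q = n$ gives the conjecture of \cite{BM1}, for $n \geq 3$, up to an effectively bounded set of exceptions.

\begin{remark}
\label{method}
Our starting point is the one of the work on Catalan's equation by Bugeaud and Hanrot \cite{BH} and Mih\u{a}ilescu \cite{Mi1}, and of \cite{Mi2, Mi3, BM1}. For $\theta$ in a certain lattice, the product of the numbers $\left((X-\zeta^a)/(X-\zeta^{-a})\right)^{\theta_a}$ has a $q$-th root $\gamma_\theta$ in $\Q(\zeta)$. This root is given by a binomial series in $1/X$, up to roots of unity which the box principle controls at some of the embeddings.

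The new step is to regard $\gamma_\theta$ as a function on an exponentially large set of vectors $\theta$, and to compare it with the polynomials in the power sums of $\theta$. The number of partitions grows slowly, so multiplication by a truncated binomial series hardly enlarges the space of these polynomials. An interpolation determinant, in the manner of Laurent \cite{La}, shows that multiplication by $\gamma$ hardly enlarges it either. On the other hand, at the primes above $Y$ the function $\gamma$ separates the values of each coordinate of $\theta$. For large $X$ the two facts are incompatible. The idea of making a determinant highly divisible by a prime is familiar from the work of Heath-Brown \cite{HB}. A rank condition of the shape of point \ref{B} occurs, for Catalan's equation, in \cite{SP}.
\end{remark}

\begin{remark}
We do not prove Conjecture \ref{conj}, and we make no attempt to compute $C$. Exponents $q \leq (\log p)^6$ are not excluded by our results. Larger exponents, up to the bound in point \ref{A}, can occur only if $h_p[q]$ is exceptionally large.

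The preprints \cite{BM2, Mi4} announce that the homogeneous form of \rf{norm} has no non-trivial solutions for $p > 3$ and odd prime $q$. This would be far stronger than our theorems. We are not aware of any confirmation of these announcements, and nothing from them is used here.
\end{remark}

Section 2 collects the tools: known bounds, a combinatorial lemma, the binomial series and the spaces of polynomials. Theorem \ref{main} is proved in Section 3. In Section 4 we pass to arbitrary $n$ and prove Theorem \ref{general}. Two crude estimates which are needed along the way are established in the Appendix.

\section{Preliminary results}

All constants implied by $\ll$ are absolute and effectively computable. The same applies to the threshold implied by the words ``$p$ large''.

\subsection{Link with the values of cyclotomic polynomials}
Let $\Phi_s$ be the $s$-th cyclotomic polynomial. The following facts are classical.

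\begin{lemma}
\label{link}
Let $s$ be an odd prime or $s = 4$, let $s_0$ be the prime dividing $s$, and let $U$ be an integer with $|U| \geq 2$. Put $e = 1$ if $U \equiv 1 \bmod s_0$, and $e = 0$ otherwise. Then $\Phi_s(U) = s_0^e A$, where $A$ is a positive integer whose prime factors are congruent to $1$ modulo $s$ and do not divide $(U^s-1)/\Phi_s(U)$. Moreover $A > 1$, unless $(U,s) = (-2,3)$.
\end{lemma}

\begin{proof}
Modulo a prime $r \neq s_0$ which divides $\Phi_s(U)$, the polynomial $T^s - 1$ is separable and $U$ has order $s$. The prime $s_0$ divides $\Phi_s(U)$ only if $U \equiv 1 \bmod s_0$, and then $\Phi_s(U) \equiv s_0 \bmod s_0^2$. Finally, $\Phi_s(U) \geq (2^s+1)/3 > s$ for primes $s \geq 5$, and the cases $s = 3, 4$ are immediate.
\end{proof}

In \rf{norm} we have $q \geq 2$. Hence $p \nmid Y$, and $e = 1$ exactly when $X \equiv 1 \bmod p$. Note also that
\begin{equation}
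\label{upper}
Y^q \leq \Phi_p(X) \leq |X|^p.
\end{equation}

\subsection{Bounds from linear forms in logarithms}
We use three known results. The first is due to Schinzel and Tijdeman, the second to Baker; see \cite{ST}, Chapters 10 and 6. The third is a special case of Matveev's theorem \cite{Ma}.

\begin{theorem}
\label{known}
Let $f \in \Z[T]$ have at least two simple roots and let $b$ be a non-zero integer.
\begin{enumerate}[(i)]
\item If $f(x) = b y^q$ in integers with $|y|, q \geq 2$, then $q$ is effectively bounded in terms of $f$ and $b$.
\item If $f(x) = b y^q$ in integers with $q \geq 3$, then $|x|$ is effectively bounded in terms of $f$, $b$ and $q$.
\item Let $a_1, a_2, a_3$ be positive integers and let $b_1, b_2, b_3$ be integers of absolute value at most $B_0$, where $B_0 \geq 3$. If $\lambda = a_1^{b_1} a_2^{b_2} a_3^{b_3} - 1 \neq 0$, then
\[ - \log |\lambda| \leq c \, \log B_0 \prod_{i=1}^3 \log \max(a_i, 2), \]
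with an effective absolute constant $c$.
\end{enumerate}
\end{theorem}

\begin{lemma}
\label{logs}
Every solution of \rf{norm} satisfies $q \ll (\log |X|)^2 \log(pq)$.
\end{lemma}

\begin{proof}
The equation gives $p^e |X-1| \cdot Y^q \cdot |X|^{-p} - 1 = -X^{-p}$. Since $p^e$ divides $X-1$, we have $p^e|X-1| \leq |X|^4$. By Theorem \ref{known}(iii) and \rf{upper},
\[ p \log |X| \ll (\log |X|)^2 \log Y \log (pq) \leq \frac{p}{q} (\log |X|)^3 \log (pq). \qedhere \]
\end{proof}

\subsection{A combinatorial lemma}
The next lemma finds, in any lattice of moderate index, many short vectors whose coordinates fall into two well separated ranges.

\begin{lemma}
\label{comb}
Let $k \geq 1$ be an integer, $L = 2^{k+1}$, and let $\Lambda \subset \Z^d$ be a subgroup of index at most $2^{(k-1)d}$. There exist a set $\Theta \subset \Lambda \cap [-L,L]^d$ with $|\Theta| \geq 2^{d/k}$, an injective map $b = (b_1, \ldots, b_d) : \Theta \to \{0,1\}^d$, and an integer $g \geq L/(6k)$, such that for all $\theta, \theta' \in \Theta$ and $1 \leq a \leq d$,
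\begin{equation}
\label{gap}
b_a(\theta) = 1, \quad b_a(\theta') = 0 \qquad \Longrightarrow \qquad \theta_a - \theta'_a \geq g.
\end{equation}
\end{lemma}

\begin{proof}
Put $u_0 = 0$ and define, for $0 \leq i < k$,
\[ g_i = \lfloor u_i/k \rfloor + 1, \qquad w_i = u_i + g_i, \qquad u_{i+1} = u_i + w_i. \]
Then $u_i = \sum_{j<i} w_j$ and $u_{i+1} = 2u_i + g_i \leq 3k g_i$. Moreover $u_{i+1} + 1 \leq (2 + 1/k)(u_i + 1)$, so $u_k < (2+1/k)^k < L$.

To each of the $2^{kd}$ tuples $(v_0, \ldots, v_{k-1})$ of vectors in $\{0,1\}^d$ we attach the point $\sum_i w_i v_i \in \Z^d$. At least $2^d$ tuples give points in one and the same coset of $\Lambda$, and we keep only these. There are an index $i$ and fixed values of $v_{i+1}, \ldots, v_{k-1}$ for which $v_i$ takes at least $2^{d/k}$ values. Otherwise, counting from $v_{k-1}$ down to $v_0$, we would find fewer than $2^d$ tuples. Choose one tuple for each of these values of $v_i$, and label the corresponding point by $v_i$.

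The $a$-th coordinates of the chosen points lie in an interval of length $w_i + u_i = u_{i+1}$. Those with label $1$ in position $a$ exceed those with label $0$ by at least $w_i - u_i = g_i$. Now subtract one of the points from all of them, and multiply by the integer $m = \lfloor L/u_{i+1} \rfloor \geq L/(2u_{i+1})$. The resulting set $\Theta$, with $b$ given by the labels and $g = m g_i$, has the required properties.
\end{proof}

\subsection{Some notation}
\label{notation}
Until the end of Section 3, we fix a solution of \rf{norm} with $p \geq 5$. Then $2p \leq 4^d$ and $p \leq 3d$. From $\Phi_p(X) \geq |X|^{2d}/2$ we obtain
\begin{equation}
\label{lower}
Y^q \geq |X|^d \qquad \hbox{if } |X| \geq 4.
\end{equation}

Let $\zeta \in \C$ be a primitive $p$-th root of unity, $\K = \Q(\zeta)$, and let $\Norm$ be the norm of $\K/\Q$. The $2d$ embeddings of $\K$ are $\sigma_c : \zeta \mapsto \zeta^c$, for $c = \pm 1, \ldots, \pm d$. The numbers
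\[ \alpha_a = \frac{X - \zeta^a}{(1-\zeta^a)^e}, \qquad a = \pm 1, \ldots, \pm d, \]
are conjugate algebraic integers, and their product $Y^q$ is prime to $p$. A common divisor of two of them divides $p$, so they are pairwise coprime. Therefore $(\alpha_a) = \eu{A}_a^q$, with pairwise coprime ideals $\eu{A}_a \subset \Z[\zeta]$ which satisfy
\[ \overline{\eu{A}_a} = \eu{A}_{-a}, \qquad \Norm(\eu{A}_a) = Y, \qquad \prod_a \eu{A}_a = (Y). \]
For $\theta \in \Z^d$ and $j \geq 1$ we define
\[ \eu{A}^\theta = \prod_{a=1}^d \left( \frac{\eu{A}_a}{\eu{A}_{-a}} \right)^{\theta_a}, \quad
\mu_\theta = \prod_{a=1}^d \left( \frac{X-\zeta^a}{X-\zeta^{-a}} \right)^{\theta_a}, \quad
s_j(\theta) = \sum_{a=1}^d \theta_a (\zeta^{aj} - \zeta^{-aj}). \]
Then $(\mu_\theta) = (\eu{A}^\theta)^q$, and all conjugates of $\mu_\theta$ have absolute value $1$. If $\theta \in [-L,L]^d$, all conjugates of the \textit{power sums} $s_j(\theta)$ have absolute value at most $pL$.

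Let $S_1, S_2, \ldots$ be indeterminates, where $S_j$ has \textit{weight} $j$. A polynomial $P$ in the $S_j$ defines a function on $\Z^d$, namely $P(\theta) = P(s_1(\theta), s_2(\theta), \ldots)$. The identity
\[ \exp \Big( - \sum_{j \geq 1} \frac{S_j T^j}{jq} \Big) = \sum_{i \geq 0} P_i \, T^i \]
defines polynomials $P_i$ with rational coefficients. All monomials of $P_i$ have weight $i$, and $P_0 = 1$.

\subsection{Auxiliary facts on binomial series}

\begin{lemma}
\label{series}
Let $1 \leq t \leq d$. There are a subgroup $\Lambda_t \subset \Z^d$ of index at most $2p \, h_p[q] \, q^t$ and numbers $\gamma_\theta \in \K^\times$, for $\theta \in \Lambda_t$, with the following properties.
\begin{enumerate}[(i)]
\item We have $(\gamma_\theta) = \eu{A}^\theta$, and all conjugates of $\gamma_\theta$ have absolute value $1$.
\item Let $L$ and $G$ be positive integers with $G \geq pL/q$, and let $\theta \in \Lambda_t \cap [-L,L]^d$. Then $Y^L \gamma_\theta \in \Z[\zeta]$ and
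\[ \Big| \sigma_c \Big( \gamma_\theta - \sum_{i < G} P_i(\theta) X^{-i} \Big) \Big| \leq \Big( \frac{4}{|X|} \Big)^G \qquad \hbox{for } c = \pm 1, \ldots, \pm t. \]
\end{enumerate}
\end{lemma}

\begin{proof}
The class of $\prod_{a=1}^d \eu{A}_a^{\theta_a}$ in $\id{C}_p$ is killed by $q$. It is therefore trivial for $\theta$ in a subgroup of index at most $h_p[q]$. For such $\theta$, this ideal is the product of a principal ideal $(\beta)$ and an ideal fixed by complex conjugation. Hence $\eu{A}^\theta = (\beta/\bar\beta)$. The unit $\mu_\theta (\beta/\bar\beta)^{-q}$ has all its conjugates on the unit circle, so it is one of the $2p$ roots of unity of $\K$. It follows that the group
\[ \Lambda_0 = \{ \theta \in \Z^d \ : \ \mu_\theta \in (\K^\times)^q \} \]
has index at most $2p \, h_p[q]$. Choosing $q$-th roots on a basis of $\Lambda_0$, we obtain a homomorphism $\theta \mapsto \gamma_\theta$ from $\Lambda_0$ to $\K^\times$ with $\gamma_\theta^q = \mu_\theta$. It satisfies (i), which implies that $Y^L \gamma_\theta$ is integral for $\theta \in [-L,L]^d$.

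Expanding $\log(1 - \zeta^{\pm ac}/X)$, we see that
\[ f_c(\theta) = \exp \Big( - \sum_{j \geq 1} \frac{\sigma_c(s_j(\theta))}{jq X^j} \Big) = \sum_{i \geq 0} \sigma_c(P_i(\theta)) X^{-i} \]
is a $q$-th root of $\sigma_c(\mu_\theta)$. Thus $\xi_c(\theta) = \sigma_c(\gamma_\theta)/f_c(\theta)$ defines a homomorphism from $\Lambda_0$ to the group of complex $q$-th roots of unity, and $\xi_{-c} = \overline{\xi_c}$. Let $\Lambda_t$ be the common kernel of $\xi_1, \ldots, \xi_t$. Its index in $\Lambda_0$ is at most $q^t$, and on it we have $\sigma_c(\gamma_\theta) = f_c(\theta)$ for $1 \leq |c| \leq t$.

Finally, $|\sigma_c(s_j(\theta))|/q \leq pL/q \leq G$. So $|\sigma_c(P_i(\theta))|$ is at most the coefficient of $T^i$ in $(1-T)^{-G}$, and
\[ \sum_{i \geq G} |\sigma_c(P_i(\theta))| \, |X|^{-i} \leq \Big( \frac{2}{|X|} \Big)^G \sum_{i \geq 0} |\sigma_c(P_i(\theta))| \, 2^{-i} \leq \Big( \frac{4}{|X|} \Big)^G. \qedhere \]
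\end{proof}

The following two estimates are of a well known kind. For completeness we prove them in the Appendix.

\begin{lemma}
\label{crude}
We have $h_p^- < p^{d/2}$. If $p$ is large, then $q \leq p^3$.
\end{lemma}

\subsection{Polynomials in the power sums}
\label{monomials}
Write $w(u)$ for the weight of a monomial $u$ in the $S_j$, and $\deg u$ for its ordinary degree. We order the monomials by weight, and lexicographically within each weight. This order is compatible with multiplication, and each monomial has finitely many predecessors.

Let $W \subset \Z^d$ be finite and non-empty. For $M \geq 0$, let $V_M(W)$ be the $\K$-space of functions on $W$ spanned by the monomials of weight at most $M$, and let $r_M(W)$ be its dimension. We put $r_M(W) = 0$ for $M < 0$.

A monomial is \textit{standard} for $W$ if, as a function on $W$, it is not a linear combination of smaller monomials. A multiple of a non-standard monomial is non-standard, so every divisor of a standard monomial is standard. Let $\id{S}_M(W)$ be the set of standard monomials of weight at most $M$. It is a basis of $V_M(W)$. We write
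\[ \partial_M(W) = \sum_{u \in \id{S}_M(W)} \deg u. \]

We shall average over $M$ rather than choose one value. Fix a real number $N > 0$ and put $z = \exp(-1/N)$. For a bounded sequence $(a_M)_{M \geq 0}$, let
\[ \langle a_M \rangle = (1-z) \sum_{M \geq 0} a_M z^M. \]
If the $a_M$ are non-negative and $G \geq 0$ is an integer, then
\begin{equation}
\label{shift}
\langle a_{M+G} \rangle \leq \exp(G/N) \, \langle a_M \rangle.
\end{equation}
Our measure for the size of $W$ is
\[ R(W) = \langle r_M(W) \rangle = \sum_{u \ \mathrm{standard}} z^{w(u)}. \]

\begin{lemma}
\label{size}
If $W$ consists of one point, then $R(W) = 1$. In general,
\[ R(W) \leq \exp(2N) \qquad \hbox{and} \qquad \langle \partial_M(W) \rangle \leq N \log(2N+1) \, R(W). \]
\end{lemma}

\begin{proof}
For a single point, the only standard monomial is $1$. In general we may sum over all monomials, which gives
\[ \log R(W) \leq - \sum_{j \geq 1} \log(1-z^j) = \sum_{i \geq 1} \frac{1}{i \, (\exp(i/N) - 1)} \leq N \sum_{i \geq 1} \frac{1}{i^2} < 2N. \]

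The degree of $u$ is the number of pairs $i, j \geq 1$ such that $S_j^i$ divides $u$. Division by $S_j^i$ maps the multiples of $S_j^i$ in $\id{S}_M(W)$ injectively into $\id{S}_{M-ij}(W)$. Hence $\partial_M(W) \leq \sum_{i,j} r_{M-ij}(W)$, and so $\langle \partial_M(W) \rangle \leq R(W) \sum_{i,j} z^{ij}$. For $x > 0$ we have $\exp(x) - 1 \geq x \exp(x/2)$ and $1 - \exp(-x) \geq x/(1+x)$. Therefore
\[ \sum_{i,j \geq 1} z^{ij} = \sum_{i \geq 1} \frac{1}{\exp(i/N) - 1} \leq N \sum_{i \geq 1} \frac{z^{i/2}}{i} = -N \log (1 - z^{1/2}) \leq N \log (2N+1). \qedhere \]
\end{proof}

\section{Proof of Theorem \ref{main}}

We put
\[ \ell = \log_2 q, \qquad \eta = \frac{1}{100 \, \ell}. \]
The theorem will follow from Lemma \ref{logs} and the next upper bound for $X$.

\begin{proposition}
\label{key}
If $p$ is large and $h_p[q]^{1/d} \leq \eta^3 q/32$, then
\[ \log |X| \leq 3 \, \eta^{-5} (\log p)^2. \]
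\end{proposition}

\subsection{Choice of the parameters}
We assume that the hypotheses of the proposition hold and that its conclusion fails. In particular $|X| \geq 16$. By Lemma \ref{crude} we have $q \leq p^3$, so $\ell \leq 5 \log p$. Since $p$ is large, this gives $\eta^2 d \geq 1$ and $d \geq \ell$.

Let $L$ be the power of $2$ with $\eta^3 q < L \leq 2 \eta^3 q$. The hypothesis implies $\eta^3 q \geq 32$, so $L = 2^{k+1}$ with $1 \leq k \leq \ell$. We set
\[ t = \lfloor d/\ell \rfloor, \qquad N = \eta d, \qquad G = \lfloor \eta^2 d \rfloor, \qquad D = pL/q, \]
and we use this value of $N$ in the averages of \S \ref{monomials}. We have $t/d \geq 50 \eta$ and $G \geq \eta^2 d/2$, while $2 \eta^3 d < D \leq 6 \eta^3 d$. Together with \rf{upper}, this gives
\begin{equation}
\label{params}
G \geq \frac{tG}{d} \geq 4D, \qquad \frac{G}{N} \leq \eta, \qquad Y^L \leq |X|^D.
\end{equation}

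The index of the group $\Lambda_t$ of Lemma \ref{series} is at most
\[ 2p \, h_p[q] \, q^t \leq 4^d \, (L/32)^d \, 2^d = 2^{(k-1)d}. \]
Lemma \ref{comb} thus provides a set $\Theta \subset \Lambda_t \cap [-L,L]^d$, a map $b$ and an integer $g$, which satisfy \rf{gap} and
\begin{equation}
\label{theta}
2^{100 \eta d} \leq |\Theta| \leq 2^d, \qquad g \geq \frac{L}{6 \ell}.
\end{equation}

From now on, $W$ denotes a non-empty subset of $\Theta$. Since $L \leq q$, every monomial $u$ satisfies
\begin{equation}
\label{entries}
u(\theta) \in \Z[\zeta], \qquad |\sigma_c(u(\theta))| \leq (pq)^{\deg u}
\end{equation}
for all $\theta \in \Theta$ and all $c$. We define
\[ E_M(W) = d \, r_M(W) + \log(pq) \, \partial_M(W). \]
The matrix $(u(\theta))$, with rows $u \in \id{S}_M(W)$ and columns $\theta \in W$, has rank $r_M(W)$. We fix a non-zero minor $\Delta_M(W) \in \Z[\zeta]$ of this order. As $r_M(W) \leq 2^d$, the logarithm of $r_M(W)!$ is at most $d \, r_M(W)$. Expanding the determinant, we find for all $c$ that
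\begin{equation}
\label{minor}
|\sigma_c(\Delta_M(W))| \leq \exp(E_M(W)).
\end{equation}

For large $p$ we have
\[ d + N \log(2N+1) \log(pq) \leq \eta d \left( 100 \, \ell + 4 (\log p)^2 \right) \leq 5 \eta d \, (\log p)^2. \]
Our assumption on $X$ gives $\eta^3 D \log |X| > 6 \eta d \, (\log p)^2$. By Lemma \ref{size}, it follows that
\begin{equation}
\label{cost}
\langle E_M(W) \rangle \leq \eta^3 D \log |X| \cdot R(W).
\end{equation}

Finally, we regard $\gamma : \theta \mapsto \gamma_\theta$ as a function on $W$, and put
\[ r^\gamma_M(W) = \dim_\K \left( V_M(W) + \gamma V_M(W) \right). \]
We shall bound this dimension from above by means of the binomial series, and from below by means of the ideals $\eu{A}_a$.

\subsection{The upper bound}

\begin{lemma}
\label{arch}
We have $\langle r^\gamma_M(W) \rangle \leq \exp(2 \eta) \, R(W)$.
\end{lemma}

\begin{proof}
We omit $W$ from the notation. Fix $M \geq 0$, and define $\rho$ by
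\[ \dim (V_{M+G} + \gamma V_M) = r_{M+G} + \rho. \]
This space has a basis which consists of the monomials in $\id{S}_{M+G}$ and of $\rho$ functions $\gamma u$ with $u \in \id{S}_M$. Evaluating the basis at suitable points of $W$, we obtain a square matrix with determinant $\Delta \neq 0$. By Lemma \ref{series}, the number $Y^{L\rho} \Delta$ is an algebraic integer.

The order of the matrix is at most $2 r_{M+G}$ and at most $2^d$. The degrees of the monomials in its rows add up to at most $2 \partial_{M+G}$. The conjugates of $\gamma_\theta$ have absolute value $1$, so \rf{entries} gives
\[ |\sigma_c(\Delta)| \leq \exp(2 E_{M+G}) \qquad \hbox{for all } c. \]

For $u \in \id{S}_M$, the function $u \sum_{i<G} P_i X^{-i}$ lies in $V_{M+G}$. It is therefore a $\K$-linear combination of the rows indexed by $\id{S}_{M+G}$, and we may subtract it from the row $\gamma u$ without changing $\Delta$. After doing so in all $\rho$ rows, we apply Lemma \ref{series}(ii) and obtain
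\[ |\sigma_c(\Delta)| \leq \exp(2 E_{M+G}) \, (4/|X|)^{G \rho} \qquad \hbox{for } c = \pm 1, \ldots, \pm t. \]
Now $|\Norm(Y^{L\rho} \Delta)| \geq 1$. We take logarithms and divide by $2d$. By \rf{params}, and since $|X|/4 \geq |X|^{1/2}$,
\[ 0 \leq \rho L \log Y + 2 E_{M+G} - \rho \, \frac{tG}{d} \log \frac{|X|}{4} \leq 2 E_{M+G} - \rho D \log |X|. \]
Consequently
\[ r^\gamma_M \leq r_{M+G} + \rho \leq r_{M+G} + \frac{2 E_{M+G}}{D \log |X|}. \]
We average over $M$, using \rf{shift} and \rf{cost}. The result is
\[ \langle r^\gamma_M \rangle \leq \exp(\eta) \, (1 + 2 \eta^3) \, R \leq \exp(2\eta) \, R. \qedhere \]
\end{proof}

\subsection{The lower bound}
Let $1 \leq a \leq d$, and split $W$ into the two parts $W_i = \{ \theta \in W : b_a(\theta) = i \}$, for $i = 0, 1$. We agree that $r_M(\emptyset) = 0$ and $\Delta_M(\emptyset) = 1$. The next lemma shows that $r^\gamma_M(W)$ can be smaller than $r_M(W_0) + r_M(W_1)$ only if the minors are highly divisible by $\eu{A}_a$.

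\begin{lemma}
\label{finite}
Let $v$ be the valuation at a prime ideal dividing $\eu{A}_a$. Then
\[ v \left( \Delta_M(W_0) \Delta_M(W_1) \right) \geq g \, v(\eu{A}_a) \left( r_M(W_0) + r_M(W_1) - r^\gamma_M(W) \right). \]
\end{lemma}

\begin{proof}
Let $\kappa$ be the last factor on the right. We may assume that $\kappa > 0$, so that $W_0$ and $W_1$ are non-empty. Let $T_i \subset W_i$ be the set of columns of the minor $\Delta_M(W_i)$, and let $A_i$ be its matrix. Consider the square matrix whose columns are indexed by $T_1$ and then $T_0$, and whose rows are the functions
\[ u \quad (u \in \id{S}_M(W_1)) \qquad \hbox{and then} \qquad \gamma u \quad (u \in \id{S}_M(W_0)). \]
These functions belong to $V_M(W) + \gamma V_M(W)$, so the corank of the matrix is at least $\kappa$.

By Lemma \ref{series}(i) and the coprimality of the ideals $\eu{A}_{\pm 1}, \ldots, \eu{A}_{\pm d}$, we have $v(\gamma_\theta) = \theta_a v(\eu{A}_a)$. Let $\tau$ be a point of $W_0$ with maximal $a$-th coordinate. We divide the second group of rows by $\gamma_\tau$, and multiply each column $\theta \in T_0$ by $\gamma_\tau/\gamma_\theta$. This does not change the corank, and the matrix becomes
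\[ A = \begin{pmatrix} A_1 & A' \\ A'' & A_0 \end{pmatrix}. \]
The entries of $A'$ are of the form $u(\theta) \gamma_\tau/\gamma_\theta$ with $\theta \in W_0$. They are $v$-integral, by the choice of $\tau$. The entries of $A''$ are of the form $u(\theta) \gamma_\theta/\gamma_\tau$ with $\theta \in W_1$. By \rf{gap}, they have valuation at least $g \, v(\eu{A}_a)$.

There is a matrix $Q$, invertible over the valuation ring of $v$, such that $QA$ has $\kappa$ zero rows. Let $\tilde{A}$ be obtained from $A$ by replacing $A''$ with $0$. Then $Q \tilde{A}$ is $v$-integral, and it has $\kappa$ rows in which all entries have valuation at least $g \, v(\eu{A}_a)$. Since $\det \tilde{A} = \Delta_M(W_0) \Delta_M(W_1)$, the lemma follows.
\end{proof}

\subsection{Removing the coordinates one at a time}
For $I \subset \{1, \ldots, d\}$, let $\id{P}(I)$ be the partition of $\Theta$ into the non-empty fibres of the map $\theta \mapsto (b_a(\theta))_{a \in I}$. We put
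\[ F(I) = \sum_{W \in \id{P}(I)} R(W). \]

\begin{lemma}
\label{step}
If $|I| \geq \eta d$, there is an $a \in I$ such that $F(I) \leq \exp(4\eta) \, F(I \setminus \{a\})$.
\end{lemma}

\begin{proof}
For $a \in I$ and $M \geq 0$, let
\[ \kappa_{a,M} = \sum_{W \in \id{P}(I)} r_M(W) - \sum_{W \in \id{P}(I \setminus \{a\})} r^\gamma_M(W), \qquad \Pi_M = \prod_{W \in \id{P}(I)} \Delta_M(W). \]
The number $\Pi_M$ is a non-zero algebraic integer which does not depend on $a$. Splitting the members of $\id{P}(I \setminus \{a\})$ according to the value of $b_a$ produces exactly the members of $\id{P}(I)$. Lemma \ref{finite} thus shows that $\eu{A}_a^{g \kappa_{a,M}}$ divides $\Pi_M$ whenever $\kappa_{a,M} > 0$. The ideals $\eu{A}_a$ are pairwise coprime and have norm $Y$. Hence, by \rf{minor},
\[ g \log Y \sum_{a \in I} \kappa_{a,M} \leq \log |\Norm(\Pi_M)| \leq 2d \sum_{W \in \id{P}(I)} E_M(W). \]
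From \rf{lower} and \rf{theta} we have
\[ g \log Y \geq \frac{L}{6\ell} \cdot \frac{d}{q} \log |X| = \frac{d}{6 \ell p} \, D \log |X| \geq 2 \eta D \log |X|. \]
Averaging over $M$ and using \rf{cost}, we conclude that
\[ \sum_{a \in I} \langle \kappa_{a,M} \rangle \leq \eta^2 d \, F(I). \]
As $|I| \geq \eta d$, some $a \in I$ satisfies $\langle \kappa_{a,M} \rangle \leq \eta F(I)$. On the other hand, Lemma \ref{arch} gives
\[ \langle \kappa_{a,M} \rangle \geq F(I) - \exp(2\eta) F(I \setminus \{a\}). \]
The claim follows, because $1 - \eta \geq \exp(-2\eta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
The map $b$ is injective, so $\id{P}(\{1, \ldots, d\})$ consists of single points and $F(\{1, \ldots, d\}) = |\Theta|$. Applying Lemma \ref{step} at most $d$ times, we reach a set $I_0$ with
\[ |I_0| < \eta d \qquad \hbox{and} \qquad |\Theta| \leq \exp(4 \eta d) F(I_0). \]
The partition $\id{P}(I_0)$ has at most $2^{\eta d}$ members. By Lemma \ref{size}, each of them contributes at most $\exp(2 \eta d)$ to $F(I_0)$. Therefore $|\Theta| \leq \exp(7 \eta d)$. This contradicts \rf{theta}, since $100 \log 2 > 7$.
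\end{proof}

\subsection{End of the proof}
Let $p_0 \geq 5$ be such that Proposition \ref{key} and Lemma \ref{crude} apply for $p \geq p_0$. For the odd primes $p < p_0$, including $p = 3$, the exponent $q$ is bounded by Theorem \ref{known}(i). If $C$ is large enough, then for these primes point \ref{A} holds, and the hypothesis of point \ref{B} is never satisfied, since $h_p[q] \geq 1$.

Let now $p \geq p_0$, so that $q \leq p^3$. Put $C_1 = 32 \, (100/\log 2)^3$, and suppose first that $h_p[q]^{1/d} \leq q/(C_1 (\log q)^3)$. This is the hypothesis of Proposition \ref{key}, which gives
\begin{equation}
\label{xbound}
\log |X| \ll (\log q)^5 (\log p)^2.
\end{equation}
By Lemma \ref{logs} we get $q \ll (\log q)^{10} (\log p)^5$. Hence $q^{5/6} \ll (\log p)^5$, that is, $q \ll (\log p)^6$. Then $(\log q)^5 \ll \log p$, and \rf{xbound} yields $\log |X| \ll (\log p)^3$. This proves point \ref{B}, and also point \ref{A} in the present case.

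In the remaining case, Lemma \ref{crude} shows that
\[ q < C_1 (\log q)^3 \, (h_p^-)^{1/d} < 27 \, C_1 \sqrt{p} \, (\log p)^3. \]
The proof of Theorem \ref{main} is complete. \qed

\section{Consequences for general exponents}

We first record two consequences of point \ref{B}.

\begin{corollary}
\label{rank}
Let $\varepsilon > 0$. Suppose that $(q, h_p^-) = 1$, or that $q$ is a prime and the $q$-rank of $\id{C}_p$ is at most $(1-\varepsilon)(p-1)/2$. If \rf{norm} has a solution, then $q \leq C(\varepsilon) (\log p)^6$, where $C(\varepsilon)$ is effectively computable.
\end{corollary}

\begin{proof}
We may assume $\varepsilon \leq 1$. In both cases $h_p[q]^{1/d} \leq q^{1-\varepsilon}$. So point \ref{B} of Theorem \ref{main} applies, unless $q$ is bounded in terms of $\varepsilon$.
\end{proof}

\begin{corollary}
For a given odd prime $p$, the number of primes $q$ for which \rf{norm} has a solution is $\ll (\log p)^6$.
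\end{corollary}

\begin{proof}
We may assume $p \geq 5$, by point \ref{A}. Let $q > C' (\log p)^6$ be such a prime, where $C'$ is a sufficiently large constant. By point \ref{B}, we have $h_p[q]^{1/d} > q/(C (\log q)^3) \geq 2$. The product of the numbers $h_p[q]$, over distinct primes $q$, divides $h_p^- < p^{d/2}$. So there are fewer than $\log_2 p$ primes of this kind.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Take a solution of \rf{nl} or of \rf{bin}. In both cases $|X| \geq 2$. Moreover $(X,n) \neq (-2,3)$, since $3$ is not a perfect power and $9$ is not divisible by the cube of a prime. Let $s$ be a divisor of $n$ which is an odd prime or equal to $4$. Such a divisor exists, because $n \geq 3$. Put $U = X^{n/s}$ and write $\Phi_s(U) = s_0^e A$, as in Lemma \ref{link}. Then $A > 1$.

Let $r$ be a prime factor of $A$. It does not divide $(X^n-1)/\Phi_s(U)$, which is a multiple of $X-1$. In the case of \rf{bin} it does not divide $B$ either, for otherwise $s$ would divide both $n$ and $\varphi^*(B)$. In both cases, the exponent of $r$ in $A$ is therefore a multiple of $q$. Thus
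\begin{equation}
\label{reduced}
\Phi_s(U) = s_0^e \, Y_1^q, \qquad Y_1 \geq 2.
\end{equation}
If $s$ is an odd prime, Theorem \ref{main} gives $q \ll \sqrt{s} \, (\log s)^3$. If $s = 4$, Theorem \ref{known}(i) gives $q \ll 1$. This proves the bounds for $q$.

Suppose now that $q \geq n^{1/2+\varepsilon}$. Then $n$ and $q$ are effectively bounded in terms of $\varepsilon$. If $q \geq 3$, we apply Theorem \ref{known}(ii) to \rf{reduced}. It bounds $U$, hence $X$, and hence also $Y$, respectively $B$ and $Z$. If $q = 2$, we are in the case of \rf{nl} with $n = 3$. There is no such solution, since $X^2 + X + 1$ lies strictly between two consecutive squares when $|X| \geq 2$.
\end{proof}

\section{Appendix}

We prove the two estimates of Lemma \ref{crude}, keeping the notation of \S \ref{notation}.

\subsection{The bound for the relative class number}
The class group of the maximal real subfield injects into that of $\K$, so $|\id{C}_p| = h_p^-$. The analytic class number formula reads
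\[ h_p^- = 2p \prod_{\chi \ \mathrm{odd}} \frac{|B_{1,\chi}|}{2}, \qquad B_{1,\chi} = \sum_{a=1}^{p-1} \chi(a) \Big( \frac{a}{p} - \frac{1}{2} \Big), \]
where $\chi$ runs over the $d$ odd characters modulo $p$. For both facts, see \cite{Wa}, Theorems 4.14 and 4.17. By the orthogonality relations,
\[ \frac{1}{d} \sum_{\chi \ \mathrm{odd}} |B_{1,\chi}|^2 = 2 \sum_{a=1}^{p-1} \Big( \frac{a}{p} - \frac{1}{2} \Big)^2 = \frac{(p-1)(p-2)}{6p} < \frac{p}{6}. \]
The inequality between the arithmetic and the geometric mean now gives
\[ h_p^- < 2p \, (p/24)^{d/2} \leq 4^d (p/24)^{d/2} < p^{d/2}. \]

\subsection{The bound $q \leq p^3$}
Suppose that $p$ is large and $q > p^3$. The group $\Lambda_1$ of Lemma \ref{series} has index at most $(4\sqrt{p})^d q$. By the box principle, it contains a vector $\theta \neq 0$ in $[-L,L]^d$, where $L = \lfloor 4 \sqrt{p} \, q^{1/d} \rfloor$. We have
\[ p^2 L/q \leq 4 p^{5/2} q^{1/d-1} \leq 4 p^{3/d - 1/2} \leq 1/2. \]
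Hence $Y^{(p-1)L} \leq |X|^{1/2}$, by \rf{upper}, and we may take $G = 1$ in Lemma \ref{series}(ii). So two conjugates of $\gamma_\theta - 1$ have absolute value at most $4/|X|$, and the others at most $2$. Moreover $\gamma_\theta \neq 1$, because $\eu{A}^\theta \neq (1)$. It follows that
\[ 1 \leq |\Norm(Y^L(\gamma_\theta - 1))| \leq |X|^{1/2} \cdot 2^{p-3} \cdot 16/X^2, \]
and so $|X| \leq 2^{p+1}$. But \rf{upper} gives $|X| \geq 2^{q/p} > 2^{p^2}$, a contradiction. \qed

\end{document}
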